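Claude

*Autonomous unpublished manuscript*

*Number theory / Théorie des nombres.*

# Triple zeros in every family of quadratic twists

**Abstract.** Every elliptic curve over $\mathbf Q$ has infinitely many quadratic twists whose $L$-function vanishes to order at least $3$ at $s=1$. Under the parity conjecture, these twists have rank at least $3$. More generally, over any number field, there are twists of rank at least $2$ with any prescribed behaviour at finitely many places. They come from one twist by an explicit polynomial of odd degree.

**Zéros triples dans toute famille de tordues quadratiques.**

**Résumé.** Toute courbe elliptique sur $\mathbf Q$ admet une infinité de tordues quadratiques dont la fonction $L$ s'annule à l'ordre au moins $3$ en $s=1$. La preuve repose sur une tordue de rang au moins $2$ par un polynôme de degré impair.

---

Throughout, $E$ is an elliptic curve $y^2=f(x)=x^3+ax+b$ over a field of characteristic zero, and $E_d$ is its quadratic twist $dy^2=f(x)$. No assumption is made on its $j$-invariant, torsion or reduction. Our two theorems are as follows.

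**Theorem 1.** *Let $E$ be defined over $k$. There is a separable polynomial $D\in k[t]$, of odd degree at most $99$, such that $E_D(k(t))$ contains two linearly independent points.*

**Theorem 2.** *Let $E$ be defined over a number field $K$. Let $S$ be a finite set of places of $K$, and let $d_0\in K^*$. There are infinitely many classes $d\in K^*/K^{*2}$ such that $d/d_0$ is a square in $K_v$ for every $v\in S$, and $E_d(K)$ has rank at least $2$.*

*If $K=\mathbf Q$, the number of squarefree integers $d$ with these properties and $|d|\le X$ is $\gg X^{1/99}/\log X$ for large $X$.*

Combining Theorem 2 with the sign of the functional equation gives three corollaries. The first is the main purpose of this note.

**Corollary 1.** *Let $E$ be any elliptic curve over $\mathbf Q$. For large $X$, there are $\gg X^{1/99}/\log X$ squarefree integers $d$ with $|d|\le X$ and*
$$\operatorname{ord}_{s=1}L(E_d,s)\ge 3 .$$
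*They can be chosen so that, for every prime $p$, the $p^\infty$-Selmer group of $E_d$ has corank at least $3$. If $E_d$ satisfies the parity conjecture, or if one primary part of its Tate–Shafarevich group is finite, then $E_d(\mathbf Q)$ has rank at least $3$.*

**Corollary 2.** *Let $E$ be any elliptic curve over $\mathbf Q$, of conductor $N$. There are infinitely many imaginary quadratic fields $L$, in which all primes dividing $N$ split, such that the Heegner point $y_L\in E(L)$ has finite order.*

**Corollary 3.** *Over a number field with a real place, every elliptic curve has infinitely many quadratic twists whose $2^\infty$-Selmer group has corank at least $3$.*

The analogue of Corollary 1 for zeros of order at least $2$ is due to Gouvêa and Mazur [7], who combined one rational point with root number $+1$. For order $3$, that argument needs two independent points together with root number $-1$.

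Mestre [11] constructed twists of rank at least $2$, and Stewart and Top [17] counted them. For $ab\ne0$, his twisting polynomial is
$$-ab\,(t^2+1)\big(b^2(t^4+t^2+1)^3+a^3t^4(t^2+1)^2\big).$$
Its values need not meet every local square class. For $a>0$, for instance, they all have the same sign. Rubin and Silverberg [14] obtained either root number when the twisting polynomial has a real root, and gave twists of rank $3$ for special curves. Naccarato [12] studies odd orders at least $3$ for the congruent number curve. The general case remained open: Costa and Lozano-Robledo [3] point out that, even under the parity conjecture, Mestre's family is not guaranteed to contain a twist of rank $3$.

The new feature of Theorem 1 is that the degree is odd, which removes every local restriction. We do not prove unconditionally that the twists in Corollary 1 have a third independent point.

## 1. Proof of Theorem 1

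As in [11], we obtain the points from morphisms of a hyperelliptic curve to $E$, and test their independence on the differential $\omega=dx/y$.

**Theorem 3.** *There is a rational function $T\in k(t)$, with a simple pole at $t=\infty$, such that the smooth projective curve $C$ given by $w^2=T(t)$ has two morphisms to $E$ with the following properties. Both have the form $(t,w)\mapsto(X(t),wY(t))$ with $X,Y\in k(t)$, and the two pull-backs of $\omega$ are linearly independent.*

In particular, $C$ has a rational Weierstrass point.

### 1.1. Lines through a point of the $x$-axis

**Lemma.** *Let $F$ be a field containing $k$. Let $c,T_0\in F$, and suppose that*
$$f(x)-T_0(x-c)^2=\prod_{i=1}^3(x-c-\xi_i),$$
*where the $\xi_i\in F$ are distinct and nonzero. Put*
$$\eta_i=1/\xi_i,\qquad (\delta_1,\delta_2,\delta_3)=(\eta_2-\eta_3,\ \eta_3-\eta_1,\ \eta_1-\eta_2),$$
$$Y_i=\xi_i\,\frac{\delta_1\delta_2\delta_3}{\delta_i^3},\qquad X_i=c+Y_i,\qquad T=X_1+X_2+X_3. \tag{1}$$
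*Then $f(x)-T(x-c)^2=\prod_i(x-X_i)$. In particular, $f(X_i)=TY_i^2$.*

*Proof.* For any $U\in F$,
$$f(c+\xi)-U\xi^2=\xi^3+(3c-U)\xi^2+f'(c)\xi+f(c).$$
The last two coefficients do not depend on $U$, and $T-3c=\sum Y_i$. It is therefore enough to show that
$$\prod Y_i=\prod\xi_i\qquad\text{and}\qquad\sum 1/Y_i=\sum 1/\xi_i .$$

The first equality is clear from (1). For the second, let $\sigma_2$ and $\sigma_3$ be the elementary symmetric functions of degrees $2$ and $3$ in the $\delta_i$. Since $\sum\delta_i=0$, we have $\delta_i^3=\sigma_3-\sigma_2\delta_i$. Since also $\sum\eta_i\delta_i=0$,
$$\sum 1/Y_i=\sigma_3^{-1}\sum\eta_i\delta_i^3=\sum\eta_i .\qquad\square$$

### 1.2. Construction of the curve

Let $P=(t,\sqrt{f(t)})$ be the generic point of $E$, and let $(n_1,n_2,n_3)=(1,2,-3)$. Write
$$n_iP=\big(x_i,\ y_i\sqrt{f(t)}\big),\qquad x_i,y_i\in k(t).$$
For $u,v\in k(t)^*$, write $u\sim v$ if $u/v$ takes the value $1$ at $t=\infty$. Multiplication by $n$ acts as the scalar $n$ on the tangent space of $E$ at the origin $O$. Hence
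$$x_i\sim t/n_i^2,\qquad y_i\sim 1/n_i^3 .$$

The three points $n_iP$ have sum zero. They therefore lie on the line $y=\lambda\sqrt{f(t)}\,(x-c)$, where
$$\lambda=\frac{y_1-y_2}{x_1-x_2}\sim\frac7{6t},\qquad c=t-\frac1\lambda\sim\frac t7 .$$
The hypotheses of the Lemma hold over $k(t)$ with
$$T_0=\lambda^2f(t),\qquad \xi_i=x_i-c=\frac{y_i}{\lambda}\sim\frac{6t}{7n_i^3}.$$
Let $X_i,Y_i,T\in k(t)$ be given by (1).

At $t=\infty$, the triple $(\eta_1:\eta_2:\eta_3)$ takes the value $(1:8:-27)$. So $(\delta_1:\delta_2:\delta_3)$ takes the value $(5:-4:-1)$. With $(m_1,m_2,m_3)=(5,-8,3)$, formula (1) gives
$$Y_i\sim\frac{120\,t}{7m_i^3},\qquad X_i\sim\frac t7\Big(1+\frac{120}{m_i^3}\Big)=\frac{7t}{m_i^2}. \tag{2}$$
Consequently
$$T\sim 7t\Big(\frac1{25}+\frac1{64}+\frac19\Big)=7\Big(\frac{49}{120}\Big)^2t,$$
and $T$ has a simple pole at infinity.

Let $C$ be the curve $w^2=T(t)$. By the Lemma, the formulas
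$$p_i(t,w)=\big(X_i(t),\ wY_i(t)\big)$$
define nonconstant morphisms $p_i:C\to E$ over $k$.

### 1.3. Independence

We show that the function $\rho=p_1^*\omega/p_3^*\omega$ on $C$ takes two different values. We may assume that $k$ is algebraically closed.

We use the following observation. Suppose that $p_1$ and $p_3$ send a point $Q\in C$ to the same point $R\in E$, and let $z$ be a local parameter at $R$. If $(z\circ p_1)/(z\circ p_3)$ takes a finite nonzero value at $Q$, then that value is $\rho(Q)$. Indeed, $\omega/dz$ is a unit at $R$, the functions $z\circ p_1$ and $z\circ p_3$ vanish to the same order at $Q$, and the characteristic is zero.

*The point above $t=\infty$.* By (2), both morphisms send this point to $O$. Take $z=x/y$. The value of $\rho$ is that of $X_1Y_3/(X_3Y_1)$, namely
$$\frac9{25}\cdot\frac{125}{27}=\frac53 .$$

*A point $Q$ above a root $e$ of $f$.* Multiplication by $-3$ fixes $(e,0)$ and acts as $-3$ on its tangent space. As $y$ is a local parameter at $(e,0)$, this gives $y_3(e)=-3$. Also $y_1=1$.

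Multiplication by $2$ is étale and sends $(e,0)$ to $O$, while $t-e$ has a double zero on $E$ at $(e,0)$. So, as functions of $t$, $x_2$ has a simple pole at $e$ and $y_2$ has a double pole. Thus $\lambda$ has a simple pole at $e$, and $c(e)=e$.

Since $\eta_i=\lambda/y_i$, the triple $(\eta_1:\eta_2:\eta_3)$ takes the value $(3:0:-1)$ at $e$. So $(\delta_1:\delta_2:\delta_3)$ takes the value $(1:-4:3)$, and (1) gives
$$(\lambda Y_1)(e)=-12,\qquad (\lambda Y_3)(e)=-3\cdot\frac{-12}{27}=\frac43 .$$
It follows that $Y_1(e)=Y_3(e)=0$ and $X_1(e)=X_3(e)=e$. Hence $p_1(Q)=p_3(Q)=(e,0)$. Taking $z=y$, we find
$$\rho(Q)=(Y_1/Y_3)(e)=-9 .$$

As $-9\ne5/3$, the forms $p_1^*\omega$ and $p_3^*\omega$ are linearly independent. This proves Theorem 3.

Now consider the points $(X_1,Y_1)$ and $(X_3,Y_3)$ of $E_T(k(t))$. The isomorphism $(x,y)\mapsto(x,wy)$, defined over $k(C)$, takes them to $p_1$ and $p_3$. A relation $up_1+vp_3=0$ with $u,v\in\mathbf Z$ gives $u\,p_1^*\omega+v\,p_3^*\omega=0$, so $u=v=0$. The two points are therefore independent.

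### 1.4. The degree

Write $f=f(t)$, and put
$$\psi_3=3t^4+6at^2+12bt-a^2,$$
$$g=t^6+5at^4+20bt^3-5a^2t^2-4abt-8b^2-a^3,$$
$$\psi_5=32f^2g-\psi_3^3,\qquad h=\psi_5-4g^2,\qquad q=8f^2-g .$$
These polynomials have degrees $4,6,12,12,6$. The usual division polynomial formulas read
$$x_1-x_2=\frac{\psi_3}{4f},\qquad x_1-x_3=\frac{8fg}{\psi_3^2},\qquad x_2-x_3=\frac{\psi_5}{4f\psi_3^2},$$
$$y_2=\frac g{8f^2},\qquad y_3=-\frac h{\psi_3^3}.$$
In particular $\lambda=q/(2f\psi_3)$. For $\{i,j,l\}=\{1,2,3\}$, formula (1) can be written
$$Y_i=-\frac{y_jy_l}{\lambda y_i}\cdot\frac{(x_i-x_j)(x_i-x_l)}{(x_j-x_l)^2}.$$
Substituting, we obtain
$$Y_1=\frac{8fg^2h\psi_3}{q\psi_5^2},\qquad Y_2=-\frac{h\psi_3\psi_5}{64fg^3q},\qquad Y_3=\frac{8fg^2\psi_5}{hq\psi_3^2},$$
$$T=3t-\frac{6f\psi_3}{q}+Y_1+Y_2+Y_3 .$$

Hence $(fg^2hq\psi_3\psi_5)^2\,T$ is a polynomial, of degree $2\cdot49+1=99$. Removing its square factors leaves a separable polynomial $D$ of odd degree at most $99$. Since $D/T$ is a square, $E_D$ is isomorphic to $E_T$ over $k(t)$. This proves Theorem 1.

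**Remark.** The passage from $(\eta_i)$ to $(1/Y_i)$ is the classical tangent construction on the plane cubic of triples with given sum and product; see [15] for this cubic. As $c$ varies, these cubics form an elliptic fibration of the Kummer surface of $E\times E$. Using such a fibration to produce new rational curves is a known device [1], [10]. Here we apply it to the curve of triples $(P,2P,-3P)$, whose twisting function $T_0$ has a simple pole at infinity but whose points are dependent. By §1.2 the pole survives the construction, and by §1.3 the dependence does not.

## 2. Proof of Theorem 2

### 2.1. The local conditions

Let $D\in K[t]$ be given by Theorem 1, with degree $r$ and leading coefficient $\gamma$. Because $r$ is odd,
$$D(\gamma d_0t)=d_0\big(\gamma^{(r+1)/2}d_0^{(r-1)/2}\big)^2\;t^r\,H(1/t),$$
where $H$ is a polynomial over $K$ with $H(0)=1$.

The squares form an open subgroup of $K_v^*$. We can therefore choose an integer $M>0$ such that, for every finite $v\in S$:

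- $M$ is divisible by the residue characteristic of $v$;
- $1+u$ and $H(u)$ are nonzero squares in $K_v$ for all $u\in M\mathcal O_v$.

For a positive integer $n$, put $t_n=(1+Mn)/M^2$. Both $t_n$ and $H(1/t_n)$ are nonzero squares at every finite $v\in S$. For large $n$, both are positive at every real place.

Let $G(n)$ be the polynomial $D(\gamma d_0t_n)$ in the variable $n$, multiplied by a nonzero square so that its coefficients lie in $\mathcal O_K$. It is separable of degree $r$. For all large integers $n$, the quotient $G(n)/d_0$ is a nonzero square in $K_v$ for every $v\in S$.

We now use Silverman's specialization theorem [16, Theorem C]: for an elliptic curve over $K(t)$ that does not become constant over $\overline K(t)$, specialization is injective on its $K(t)$-points at all but finitely many elements of $K$. It applies to $E_D$, which has bad reduction at the roots of $D$. So $E_{G(n)}(K)$ has rank at least $2$ for all large $n$.

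### 2.2. The number of twists

It remains to count the square classes of the $G(n)$. We use a standard argument with ramified primes; compare [6].

Let $B$ be large. Consider the primes $p$ with $\sqrt B<p\le B$ that split completely in a fixed finite Galois extension of $\mathbf Q$ containing $K$ and the roots of $G$. By Chebotarev's theorem, there are $\gg B/\log B$ of them.

For each such $p$, choose a prime $\mathfrak p$ of $K$ above it. Then $G$ has a simple root in $\mathcal O_K/\mathfrak p=\mathbf F_p$, represented by an integer $n$ with $p\le n<2p$. We have
$$G(n+p)\equiv G(n)+pG'(n)\pmod{\mathfrak p^2}.$$
So one of $n$ and $n+p$, which we call $n_p$, satisfies $\operatorname{ord}_{\mathfrak p}G(n_p)=1$.

If $G(n_p)$ and $G(n_{p'})$ have the same square class, then $p'$ divides the norm of $G(n_p)$. This norm is a nonzero integer of size $O(B^{r[K:\mathbf Q]})$, so it has $O(1)$ prime factors greater than $\sqrt B$. Thus the $G(n_p)$ represent $\gg B/\log B$ classes. Since $n_p>\sqrt B$, all these classes have the properties established in §2.1.

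If $K=\mathbf Q$, their squarefree representatives are $O(B^{99})$. Taking $B$ to be a small constant times $X^{1/99}$ proves Theorem 2.

## 3. Proof of the corollaries

Write $W(A)$ for the root number of an elliptic curve $A$ over a number field, and $s_p(A)$ for the corank of its $p^\infty$-Selmer group. The rank of $A$ is at most $s_p(A)$, with equality if the $p$-primary part of the Tate–Shafarevich group is finite. The parity conjecture asserts that $(-1)^{\operatorname{rank}A}=W(A)$.

### 3.1. The case of the rational field

Let $A$ be an elliptic curve over $\mathbf Q$, of conductor $N_A$. We use four known results.

(a) The function $L(A,s)$ is entire, and its order at $s=1$ is odd exactly when $W(A)=-1$. This follows from modularity [2].

(b) If that order is $0$ or $1$, it equals the rank of $A(\mathbf Q)$ (Gross–Zagier [8], Kolyvagin [9]).

(c) For every prime $p$, one has $(-1)^{s_p(A)}=W(A)$ (T. and V. Dokchitser [4]).

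(d) If the character $\chi$ of $\mathbf Q(\sqrt u)$ has conductor prime to $N_A$, then $W(A_u)=\chi(-N_A)W(A)$; see [7], [13].

*Proof of Corollary 1.* Let $N$ be the conductor of $E$. The integer $1-8N$ is negative, and it is a square in $\mathbf Q_p$ for every $p\mid 2N$. By (d), $W(E_{1-8N})=-W(E)$. So there is a $d_0\in\{1,\,1-8N\}$ with $W(E_{d_0})=-1$.

Apply Theorem 2 to this $d_0$, with $S$ consisting of the real place and the primes dividing the conductor of $E_{d_0}$. Let $d$ be one of the resulting integers. Then (d), applied to $A=E_{d_0}$ and $u=d/d_0$, gives $W(E_d)=-1$.

By (a), the order of $L(E_d,s)$ at $s=1$ is odd. By (b), it is not $1$, since $E_d(\mathbf Q)$ has rank at least $2$. It is therefore at least $3$.

By (c), each $s_p(E_d)$ is odd. It is at least $2$, hence at least $3$. Under either additional hypothesis of the corollary, the rank is odd, hence also at least $3$. $\square$

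*Proof of Corollary 2.* Apply Theorem 2 with $d_0=1-8N$, and with $S$ consisting of the real place and the primes dividing $2N$. The fields $L=\mathbf Q(\sqrt d)$ so obtained are imaginary, and every prime dividing $2N$ splits in them. Moreover, $E(L)$ has rank at least $2$. Kolyvagin's theorem [9] says that $E(L)$ has rank $1$ whenever $y_L$ has infinite order. So $y_L$ has finite order. $\square$

**Remark.** The proof of Corollary 1 works for any $d_0$ with $W(E_{d_0})=-1$, and $S$ may be enlarged at will. So if finitely many local square classes are prescribed, and some twist in those classes has root number $-1$, then infinitely many twists in those classes have a zero of order at least $3$.

### 3.2. The case of a number field with a real place

*Proof of Corollary 3.* Let $E$ be defined over $K$. For a quadratic extension $L=K(\sqrt d)$, the $2$-parity theorem of [5] states that $(-1)^{s_2(E/L)}=W(E/L)$. Also,
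$$s_2(E/L)=s_2(E/K)+s_2(E_d/K).$$

Choose $\varepsilon\in\{0,1\}$ so that $s_2(E/K)+\varepsilon$ is odd. Let $S$ consist of the infinite places and the places of bad reduction. By weak approximation, there is a $d_0\in K^*$ that is a square at the finite places of $S$ and is negative at exactly $\varepsilon$ real places. Let $d$ be any nontrivial class given by Theorem 2.

We compute $W(E/L)$ as a product of local root numbers. The places of good reduction contribute $1$. The places of bad reduction split in $L$, so their contributions cancel in pairs. Each infinite place of $L$ contributes $-1$, and the number of these places is congruent to $\varepsilon$ modulo $2$.

Thus $W(E/L)=(-1)^\varepsilon$, and $s_2(E_d/K)$ is odd. It is at least $2$ by Theorem 2, so it is at least $3$. $\square$

## Bibliographical references

[1] F. Bogomolov and Yu. Tschinkel, *Density of rational points on elliptic K3 surfaces*, Asian J. Math. 4 (2000).

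[2] C. Breuil, B. Conrad, F. Diamond and R. Taylor, *On the modularity of elliptic curves over $\mathbf Q$: wild 3-adic exercises*, J. Amer. Math. Soc. 14 (2001).

[3] D. T. Costa and Á. Lozano-Robledo, *Elliptic curve rank growth in multi-quadratic extensions*, arXiv:2610.31925.

[4] T. Dokchitser and V. Dokchitser, *On the Birch–Swinnerton-Dyer quotients modulo squares*, Ann. of Math. 172 (2010).

[5] T. Dokchitser and V. Dokchitser, *Root numbers and parity of ranks of elliptic curves*, J. reine angew. Math. 658 (2011).

[6] R. Dvornicich and U. Zannier, *Fields containing values of algebraic functions*, Ann. Scuola Norm. Sup. Pisa 21 (1994).

[7] F. Gouvêa and B. Mazur, *The square-free sieve and the rank of elliptic curves*, J. Amer. Math. Soc. 4 (1991).

[8] B. Gross and D. Zagier, *Heegner points and derivatives of $L$-series*, Invent. Math. 84 (1986).

[9] V. A. Kolyvagin, *Euler systems*, The Grothendieck Festschrift, vol. II, Birkhäuser, 1990.

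[10] M. Kuwata and L. Wang, *Topology of rational points on isotrivial elliptic surfaces*, Internat. Math. Res. Notices (1993).

[11] J.-F. Mestre, *Rang de courbes elliptiques d'invariant donné*, C. R. Acad. Sci. Paris, Sér. I, 314 (1992).

[12] F. Naccarato, *On elliptic curves with prescribed analytic rank at least 2*, arXiv:2611.21447.

[13] D. E. Rohrlich, *Variation of the root number in families of elliptic curves*, Compositio Math. 87 (1993).

[14] K. Rubin and A. Silverberg, *Rank frequencies for quadratic twists of elliptic curves*, Experiment. Math. 10 (2001).

[15] A. Schinzel, *Triples of positive integers with the same sum and the same product*, Serdica Math. J. 22 (1996).

[16] J. H. Silverman, *Heights and the specialization map for families of abelian varieties*, J. reine angew. Math. 342 (1983).

[17] C. L. Stewart and J. Top, *On ranks of twists of elliptic curves and power-free values of binary forms*, J. Amer. Math. Soc. 8 (1995).
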